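\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fk}{\mathfrak k}

\begin{document}

\baselineskip=15.5pt

\title[Local homogeneity of holomorphic Riemannian metrics]{Local homogeneity of holomorphic Riemannian metrics in dimension four and in algebraic dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every holomorphic Riemannian metric on a compact complex fourfold is locally homogeneous, and so is every holomorphic geometric structure of affine type on such a fourfold. The proof rests on a structure theorem valid in all dimensions. On a compact complex manifold with trivial canonical bundle, the orbits of the volume preserving local Killing fields of a holomorphic rigid geometric structure are compact, and they are the fibers of a submersion onto a Moishezon orbifold. In algebraic dimension zero such a structure is therefore locally homogeneous.
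\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the following question: {\it is a holomorphic Riemannian metric on a compact complex manifold locally homogeneous?} Biswas and Dumitrescu conjectured a positive answer, and they made the same conjecture for holomorphic geometric structures of affine type on manifolds with trivial canonical bundle \cite[Conjectures 1.1 and 1.2]{BD2}.

A compact K\"ahler manifold with a holomorphic Riemannian metric is covered by a torus \cite{IKO}, so the question is about non-K\"ahler manifolds. Examples include the parallelizable manifolds and Ghys' deformations of ${\rm SL}(2,\C)/\Gamma$ \cite{Gh}. Dumitrescu gave a positive answer for surfaces \cite{D1} and for threefolds \cite{D2}. The latter result is the starting point of the uniformization theorem of Dumitrescu and Zeghib \cite{DZ}.

In higher dimension, local homogeneity has been obtained under additional hypotheses. It holds if the tangent bundle is polystable for a Gauduchon metric \cite{BD1}, or if the manifold carries a nef and big class \cite{BDG}. In algebraic dimension zero it is known on a dense open subset \cite{D3}. One of its consequences, the infiniteness of the fundamental group, was proved for algebraic dimension at most one in \cite{BD1} and in general in \cite{BD2}.

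We settle the question in dimension four.

\begin{theorem}\label{thm: four}
Let $X$ be a compact connected complex manifold of dimension four with a holomorphic Riemannian metric $g$. A holomorphic tensor on $X$ that vanishes at one point vanishes identically. Every holomorphic geometric structure of affine type on $X$, and in particular $g$, is locally homogeneous.
\end{theorem}

The main tool has no restriction on the dimension. Gromov's theory \cite{Gr} describes the orbits of the local Killing fields of a rigid structure on a dense open set, and allows smaller orbits in the complement. We show that a holomorphic volume form excludes the smaller orbits.

\begin{theorem}\label{thm: orbits}
Let $X$ be a compact connected complex manifold with a nowhere vanishing holomorphic volume form $\Omega$. Let $\phi$ be the juxtaposition of $\Omega$, of a holomorphic rigid geometric structure, and of finitely many meromorphic geometric structures. Then all orbits of the local Killing fields of $\phi$ are compact complex submanifolds of the same dimension. They are the fibers of a holomorphic submersion $\pi:X\longrightarrow B$ onto a compact Moishezon orbifold.
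\end{theorem}

\begin{corollary}\label{cor: zero}
Let $X$ be a compact connected complex manifold of any dimension.
\begin{enumerate}
\item If $K_X$ is trivial and $X$ has algebraic dimension zero, then every holomorphic rigid geometric structure on $X$ is locally homogeneous.
\item If $K_X$ is trivial and $X$ admits a holomorphic rigid geometric structure, then the algebraic reduction of $X$ is realized by a holomorphic submersion onto an orbifold.
\item A holomorphic Riemannian metric on $X$ is locally homogeneous if it is so on some nonempty open subset, or if $X$ has algebraic dimension zero.
\end{enumerate}
\end{corollary}

For Theorem \ref{thm: orbits} we view the volume form of an orbit as a cohomology class of the Killing algebra. This idea comes from the work of Goldman and Hirsch on flat affine manifolds \cite{GH}. Here the class is nonzero because a holomorphic volume form cannot become exact on a Zariski open set. The same class then bounds the volumes of the orbits.

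For Theorem \ref{thm: four} we use Gauduchon degrees, as in \cite{BD1}. A tensor with a zero makes $TX$ unstable. The Harder--Narasimhan filtration then gives either a parallel field of null planes or a totally geodesic foliation by null hypersurfaces. These are the complex analogues of the Walker and Kundt metrics of pseudo-Riemannian geometry. We exclude both by comparing them with the fibration $\pi$.

Section \ref{sec: rigid} collects the facts on rigid geometric structures that we use. Theorem \ref{thm: orbits} and its corollary are proved in Section \ref{sec: orbits}. Section \ref{sec: HN} describes the Harder--Narasimhan filtration in dimension four, and Section \ref{sec: four} completes the proof of Theorem \ref{thm: four}.

\section{Rigid geometric structures and their orbits}\label{sec: rigid}

Let $X$ be a compact connected complex manifold of dimension $n$. Write $R^r(X)$ for its bundle of $r$-frames, and $D^r$ for the structure group of this bundle. By a Zariski open subset we mean the complement of a nowhere dense closed analytic subset.

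\begin{definition}
A {\it holomorphic} (respectively, {\it meromorphic}) {\it geometric structure} is a holomorphic (respectively, meromorphic) section of a bundle $R^r(X)\times_{D^r}Z$, where $Z$ is a quasi-projective variety with an algebraic action of $D^r$. It has {\it affine type} if $Z$ is affine.
\end{definition}

Rigidity is meant in the sense of \cite{Gr}. Holomorphic affine connections and holomorphic Riemannian metrics are rigid. A {\it local isometry} is a local biholomorphism preserving the structure, and a {\it Killing field} is a local holomorphic vector field whose flow consists of local isometries. The structure is {\it locally homogeneous} if its Killing fields span every tangent space.

The first statement below is due to Nomizu, Amores and Gromov \cite{No,Am,Gr}. The second is Gromov's Frobenius theorem \cite[\S1.6]{Gr}, \cite{Be}, and the third follows from it by Rosenlicht's theorem \cite{Ro}. For the meromorphic setting see \cite{D3}.

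\begin{theorem}\label{thm: gromov}
Let $\phi$ be the juxtaposition of a holomorphic rigid geometric structure and finitely many meromorphic geometric structures on $X$.
\begin{enumerate}
\item The Killing fields of $\phi$ form a local system $\cK$ of finite dimensional Lie algebras on $X$.
\item Let $\Phi:R^r(X)\dashrightarrow Z$ be a jet of $\phi$ of sufficiently high order. Over a Zariski open subset $X^\circ$, the map $\Phi$ is holomorphic of constant rank, and two frames with the same image are related by a unique germ of local isometry. At a frame over $x\in X^\circ$, the lifts of Killing fields identify $\cK_x$ with the tangent space to the fiber of $\Phi$.
\item Let $p=n-d$ be the generic dimension of the orbits of $\cK$. There are $d$ rational $D^r$-invariant functions on the Zariski closure of the image of $\Phi$ which induce meromorphic functions $h_1,\ldots,h_d$ on $X$ with $dh_1\wedge\cdots\wedge dh_d\ne0$.
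\end{enumerate}
\end{theorem}

Let $P$ be a connected component of a fiber of $\Phi$ over $X^\circ$, and fix a frame in $P$, lying over $x$. By (2), $P$ is locally modelled on a Lie group with Lie algebra $\cK_x$, and local isometries act as left translations. Every element of $\Lambda^\bullet\cK_x^*$ therefore extends uniquely to a holomorphic form on $P$ invariant under all local isometries. On these forms the exterior derivative is, up to sign, the differential of the cochain complex of $\cK_x$.

An equivariant projective compactification of $D^r$ compactifies $R^r(X)$ to a space projective over $X$. Being equivariant, $\Phi$ is meromorphic on this space. Hence $P$ is Zariski open in its closure, which is a compact analytic space projective over $X$.

\section{Killing fields and holomorphic volume forms}\label{sec: orbits}

\subsection{Exactness on Zariski open subsets}

\begin{lemma}\label{lem: exact}
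Let $F$ be a compact connected complex manifold of dimension $p$, and let $\eta$ be a holomorphic $p$-form on $F$. Let $f:Y\longrightarrow F$ be a surjective projective morphism with $Y$ irreducible, and let $U\subset Y$ be a smooth Zariski open subset. If $\alpha$ is a closed $p$-form on $F$ and $f^*\alpha$ is exact on $U$, then
$$\int_F\alpha\wedge\overline\eta\,=\,0\,.$$
In particular, if $\eta\neq0$, then $f^*\eta$ is not exact on $U$.
\end{lemma}

\begin{proof}
Let $\dim Y=p+m$, and let $\gamma$ be a Chern form of a relatively ample line bundle. After resolving and shrinking $U$, we may assume that $Y$ is smooth and that $D=Y\setminus U$ is a simple normal crossing divisor. The class of $f^*\alpha$ vanishes on $U$, so it is Poincar\'e dual to a piecewise smooth cycle in $D$. The closed form $f^*\overline\eta\wedge\gamma^m$ has type $(m,p+m)$, so it restricts to zero on every component of $D$. Therefore
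$$\int_Yf^*(\alpha\wedge\overline\eta)\wedge\gamma^m\,=\,0\,.$$
The integral of $\gamma^m$ over a general fiber of $f$ is a positive constant, and the lemma follows.
\end{proof}

\subsection{General orbits}

In the rest of this section $X$, $\Omega$ and $\phi$ are as in Theorem \ref{thm: orbits}. We assume $p>0$, since otherwise that theorem is clear.

Let $X'$ be a functorial resolution \cite{Wl} of the graph of $h=(h_1,\ldots,h_d)$. Killing fields preserve $h$, so they lift to $X'$. A {\it general fiber} $F$ is a connected component of a fiber of $X'\longrightarrow(\C\mathbb P^1)^d$ over a sufficiently small Zariski open subset. It is a compact manifold of dimension $p$, and $\cK$ is transitive on a dense open subset of it. It carries the nonzero $\cK$-invariant holomorphic $p$-form
$$\eta\,=\,\Omega/(dh_1\wedge\cdots\wedge dh_d)\,.$$

For $x\in F$, evaluation of $\eta$ on Killing fields at $x$ gives a cochain $\eta_x\in\Lambda^p\cK_x^*$. It is a cocycle because $\eta$ is closed and invariant. Put
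\begin{equation}\label{eq: class}
c(x)\,=\,[\eta_x]\,\in\,H^p(\cK_x,\C)\,.
\end{equation}

\begin{proposition}\label{prop: class}
Along a general fiber $F$, the class $c$ is locally constant and nonzero. The general fibers are orbits of $\cK$ in $X$, and their union $X^*$ is Zariski open in $X$.
\end{proposition}

\begin{proof}
For Killing fields $\xi,\xi_1,\ldots,\xi_p$ we have
$$\xi\cdot\eta(\xi_1,\ldots,\xi_p)\,=\,\sum_i\eta(\xi_1,\ldots,[\xi,\xi_i],\ldots,\xi_p)\,.$$
A Lie algebra acts trivially on its own cohomology, so $\xi\cdot c=0$. Thus $dc=0$ on a dense open subset of $F$, and hence on all of $F$.

Take a component $P$ of a fiber of $\Phi$ lying over $F$. The pullback of $\eta$ to $P$ is the invariant form defined by $\eta_x$. If $c=0$, this form is exact. That contradicts Lemma \ref{lem: exact}, applied to the closure of $P$ in the compactified frame bundle pulled back to $F$.

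Consequently $\eta_x\ne0$ at {\it every} $x\in F$. So $\cK$ is transitive on $F$, and the pullback of $\Omega$ to $X'$ has no zero on $F$. The second fact means that $F$ misses the exceptional locus of $X'\longrightarrow X$.
\end{proof}

For $x\in X^*$, let $F_x$ be the orbit of $x$, and put
$$v(x)\,=\,i^{p^2}\int_{F_x}\eta\wedge\overline\eta\,.$$

\begin{proposition}\label{prop: hermitian}
Let $U\subset X$ be any coordinate ball, and let $\fk=\cK(U)$. There is a Hermitian form $H$ on $H^p(\fk,\C)$ such that
$$v(x)\,=\,H(c(x),c(x))\qquad\text{for all }x\in U\cap X^*\,.$$
\end{proposition}

\begin{proof}
Choose a small $d$-dimensional polydisc $\Sigma\subset U\cap X^*\cap X^\circ$ transverse to the orbits, and a holomorphic section $\sigma$ of $R^r(X)$ over $\Sigma$. Identify the cohomology groups of the $F_x$, $x\in\Sigma$, by parallel transport. The class $\kappa(x)$ of $\eta|_{F_x}$ is holomorphic in $x$. Put
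$$\langle x,x'\rangle\,=\,i^{p^2}\int\kappa(x)\cup\overline{\kappa(x')}\,.$$
We claim that, for fixed $x'\in\Sigma$, there is a linear form $\lambda$ on $H^p(\fk,\C)$ such that $\langle x,x'\rangle=\lambda(c(x))$ for all $x\in\Sigma$.

Let $P$ be the component through $\sigma(x')$ of a fiber of $\Phi$. By Lemma \ref{lem: exact}, pairing with $i^{p^2}\overline{\kappa(x')}$ kills the kernel of $H^p(F_{x'},\C)\longrightarrow H^p(P,\C)$. This pairing is therefore integration over the projection of a compact cycle $\Gamma$ in $P$, with complex coefficients.

For $q\in P$, let $\gamma_q$ be the germ of local isometry sending $\sigma(x')$ to $q$. For $x$ near $x'$, the map
$$j_x(q)\,=\,\gamma_q(\sigma(x))$$
is defined near $\Gamma$ and near $\sigma(x')$. Its values lie over $F_x$, it depends continuously on $x$, and $j_{x'}$ is the identity. Hence $\langle x,x'\rangle=\int_\Gamma j_x^*\eta$. As $j_x$ commutes with local isometries, $j_x^*\eta$ is the invariant form on $P$ defined by the cocycle $\eta_x\in\Lambda^p\fk^*$. Its integral over $\Gamma$ is a linear function of $c(x)$. This proves the claim near $x'$, and then on $\Sigma$ by analytic continuation.

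By the claim and Hermitian symmetry, the formula $H(c(x),c(x'))=\langle x,x'\rangle$ defines a Hermitian form on the span of $c(\Sigma)$. Extend it arbitrarily to $H^p(\fk,\C)$. Both $v$ and $c$ are locally constant along the orbits, so $v=H(c,c)$ on a neighborhood of $\Sigma$. Both sides are real analytic on the connected set $U\cap X^*$, so they agree on it.
\end{proof}

\subsection{Special orbits}

\begin{proof}[Proof of Theorem \ref{thm: orbits}]
Fix Hermitian metrics on $TX$ and on $\cK\otimes\cO_X$. Let $J(x)$ be the norm of the evaluation map $\Lambda^p\cK_x\longrightarrow\Lambda^pT_xX$. The function $J$ is continuous on $X$, and it vanishes exactly where the orbit has dimension less than $p$.

Cover $X$ by finitely many balls, each relatively compact in a coordinate ball. Proposition \ref{prop: hermitian} gives a constant $C$ such that $v(x)\le C\|\eta_x\|^2$ on $X^*$, where the norm is that of $\Lambda^p\cK_x^*$. With a suitable normalization of the Hermitian volume, every general fiber $F$ then satisfies
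\begin{equation}\label{eq: bound}
\int_FJ^{-2}\,d{\rm vol}\,=\,\int_F\frac{i^{p^2}\eta\wedge\overline\eta}{\|\eta_x\|^2}\,\le\,C\,.
\end{equation}
Since $J$ is bounded, the general fibers have bounded volume.

Take any $x_0\in X$, and points $x_j\in X^*$ tending to $x_0$. By Bishop's theorem \cite{Bi}, a subsequence of the $F_{x_j}$ converges to a compact analytic $p$-cycle whose support contains $x_0$. Let $F'$ be an irreducible component of this cycle through $x_0$. It is invariant under the local flows of $\cK$. Pass to the limit in \eqref{eq: bound}, first with $J+\epsilon$ in place of $J$. We obtain
\begin{equation}\label{eq: limit}
\int_{F'}J^{-2}\,d{\rm vol}\,\le\,C\,.
\end{equation}
Thus $A=F'\cap\{J=0\}$ is a proper invariant analytic subset of $F'$.

Suppose that $A$ is nonempty, and consider the normalized blow-up of $F'$ along $A$. The local flows lift to it and preserve the exceptional divisor. Near a general point of this divisor, choose coordinates $z_1,\ldots,z_p$ in which it is $\{z_1=0\}$. The exterior product of any $p$ lifted Killing fields is divisible by $z_1$. So the pullback of $J^{-2}d{\rm vol}$ is at least a positive constant times $|z_1|^{-2}$ times Lebesgue measure. This contradicts \eqref{eq: limit}.

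Hence $J>0$ on $X$, and $F'$ is the orbit of $x_0$. The orbits form a regular holomorphic foliation with compact leaves of bounded volume. By Epstein's theorem \cite{Ep}, such a foliation has finite holonomy groups and a Hausdorff leaf space. The leaf space is therefore a compact complex orbifold $B$ of dimension $d$. The functions $h_1,\ldots,h_d$ descend to $B$, so $B$ is Moishezon.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: zero}]
In (1), the orbifold $B$ must be a point. For (2), include in $\phi$ generators of the field of meromorphic functions of $X$. They descend to $B$, so $\pi$ is the algebraic reduction. For (3), pass to an unramified cover of degree at most two on which the metric has a holomorphic volume form. All Killing fields of the metric preserve this form, and under either hypothesis $B$ is a point.
\end{proof}

\subsection{The space of orbits}

Bundles, divisors and coordinates on $B$ are understood in the orbifold sense. Let $\cF\subset TX$ be the tangent bundle to the orbits. We have an exact sequence of vector bundles
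$$0\longrightarrow\cI\longrightarrow\cK\otimes\cO_X\longrightarrow\cF\longrightarrow0\,,$$
where $\cI_x$ is the isotropy algebra at $x$. The form $\Omega$ identifies $\det\cF$ with $\pi^*K_B$. Degrees on $X$ are taken with respect to any Gauduchon metric \cite{Ga}.

\begin{proposition}\label{prop: base}
\mbox{}
\begin{enumerate}
\item If a line bundle on $B$ has a holomorphic connection, its pullback to $X$ has degree zero.
\item If $\cI=0$, then $\deg\pi^*K_B=0$.
\item If $d=1$, then $\deg\pi^*K_B\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A power of the bundle descends to the space underlying $B$. Pull it back to a projective resolution of that space. Holomorphic forms extend to resolutions of quotient singularities \cite{St}, so the pullback has a holomorphic connection. Its real Chern class vanishes, and it therefore has a flat Hermitian metric. The local weights of this metric are pluriharmonic, hence constant on the fibers of the resolution. So the metric descends to a flat metric over $B$.

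(2) Integration of $i^{p^2}\eta\wedge\overline\eta$ along the fibers defines a smooth Hermitian metric on $K_B^{-1}$. The frame dual to $dh_1\wedge\cdots\wedge dh_d$ has squared norm $v$. If $\cI=0$, then $\dim\fk=p$, and $H^p(\fk,\C)$ is a line. By Proposition \ref{prop: hermitian}, $\log v$ is then pluriharmonic, so the metric is flat.

(3) The rule $\partial/\partial u\longmapsto[\Omega/du]$ is a nonzero holomorphic map from $TB$ to the flat bundle with fibers $H^p(F,\C)$. If $\deg TB>0$, the orbifold fundamental group of $B$ is finite, so this flat bundle is unitary. A unitary flat bundle has no subsheaf of positive degree. Hence $\deg K_B\geq0$.
\end{proof}

When $p=0$ we have $B=X$, and the proposition remains true.

\section{Harder--Narasimhan filtration in dimension four}\label{sec: HN}

From now on $(X,g)$ is as in Theorem \ref{thm: four}, and $\nabla$ is the Levi-Civita connection. We argue by contradiction and assume that
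\begin{equation}\label{eq: assumption}
\text{\it a nonzero holomorphic tensor $\tau$ on $X$ vanishes at some point.}
\end{equation}
After passing to a double cover if necessary, $g$ has a holomorphic volume form $\Omega$. We identify $TX$ with $T^*X$ using $g$. In $\nabla\alpha$, the first tensor factor is the direction of differentiation. Tensor products of line bundles are written by juxtaposition.

\subsection{The positive part of the tangent bundle}

Fix a Gauduchon metric. A nonzero effective divisor has positive degree, so a nonzero section of a line bundle of degree zero vanishes nowhere. Harder--Narasimhan filtrations exist \cite{Br}. A vector bundle is semistable if and only if it has an approximate Hermitian--Einstein structure \cite{NZ}. Hence tensor powers and symmetric powers of a semistable bundle are semistable.

Let $V\subset TX$ be the largest term of the Harder--Narasimhan filtration whose graded pieces all have positive slope. Every nonzero torsionfree quotient of $V$ has positive degree, and every subsheaf of $TX/V$ has degree at most zero. Since $TX$ is self-dual, the filtration is preserved by taking orthogonals. So $V$ is totally null, and its rank is $0$, $1$ or $2$. The rank is zero exactly when $TX$ is semistable.

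For a saturated totally null subsheaf $N$ of rank two, the second fundamental form is the homomorphism
\begin{equation}\label{eq: sff}
\det N\longrightarrow T^*X\,,\qquad a\wedge b\longmapsto g(\nabla a,b)\,.
\end{equation}
It is defined at first outside codimension two, and extends by Hartogs' theorem.

\begin{lemma}\label{lem: plane}
If $V=N$ has rank two, then $N$ is a parallel subbundle. For every local function $u$ constant along its leaves, $\nabla du$ is a section of ${\rm S}^2N$.
\end{lemma}

\begin{proof}
The degree of $\det N$ exceeds the maximal slope of $TX$, so \eqref{eq: sff} vanishes. The coherent sheaf $TX/N$ then has a connection, and hence is locally free. Since $du$ is a section of $N^\perp=N$, the symmetric tensor $\nabla du$ lies in $T^*X\otimes N$, and so in ${\rm S}^2N$.
\end{proof}

Now suppose that $V=L$ has rank one. It is a subbundle over the complement $X_1$ of an analytic subset of codimension at least two. It lies in exactly two totally null planes $N_+$ and $N_-$, which are distinguished by $\Omega$. They extend to saturated subsheaves of $TX$. Put $M=(\det N_+)L^{-1}$. Over $X_1$ we have
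$$N_\pm/L\,=\,M^{\pm1}\,,\qquad S\,:=\,L^\perp/L\,=\,M\oplus M^{-1}\,.$$
Both summands have degree at most zero, so $\deg M=0$.

\begin{lemma}\label{lem: line}
Over $X_1$, the bundles $L$, $N_\pm$ and $L^\perp$ are parallel along $L^\perp$. In particular, $L^\perp$ is integrable. For every local submersion $u$ constant along its leaves,
\begin{equation}\label{eq: W}
\nabla du\,=\,du\otimes W+W\otimes du
\end{equation}
for a unique local section $W$ of $L^\perp$.
\end{lemma}

\begin{proof}
As $\deg N_\pm=\deg L>0$, the map \eqref{eq: sff} for $N_\pm$ takes values in $L$. Forms in $L$ vanish on $L^\perp$, so $N_\pm$ is parallel along $L^\perp$. The same then holds for $L=N_+\cap N_-$ and for $L^\perp$.

Thus the symmetric tensor $\nabla du$ vanishes on $L^\perp\times L^\perp$, which gives \eqref{eq: W} for a unique one-form $W$. Differentiating $g(du,du)=0$ gives $g(W,du)=0$.
\end{proof}

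\subsection{Invariant functions and tensors}

Apply Theorem \ref{thm: orbits} to $\phi=(g,\Omega,\tau,V)$. From now on, {\it invariant} means invariant under the Killing fields $\cK$ of this structure. By \eqref{eq: assumption} they are not transitive, so $d\ge1$. Put
$$\cC\,=\,\pi^*T^*B\,=\,\cF^\perp\,\subset\,TX\,.$$
Invariant local functions, and invariant local sections of $\cC$, are pulled back from charts of $B$. We call them {\it basic}. The algebra $\cI_x$ acts faithfully on $T_xX$ by skew-symmetric endomorphisms, and it annihilates the value at $x$ of every invariant local tensor.

Let $Q\subset{\rm SO}(4,\C)$ be the stabilizer of a totally null subspace of dimension ${\rm rank}\,V$. Let $E$ be the principal $Q$-bundle of oriented orthonormal frames adapted to $V$. It is defined over $X_1$ if $V$ has rank one, and over $X$ otherwise.

\begin{lemma}\label{lem: ratio}
There are a vector bundle $\cE$, associated to $E$ by an algebraic representation of $Q$, and nonzero invariant holomorphic sections $s_0,\ldots,s_d$ of $\cE$ such that $s_i=h_is_0$. In particular, a nonzero invariant section of $\cE$ vanishes on a divisor.

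If $V$ has rank one, we may take $\cE=L^kM^m$ with $k>0$, and the sections extend to $X$.
\end{lemma}

\begin{proof}
Normal coordinates embed $E$ in $R^r(X)$. In these coordinates the value of $V$ at the origin is a fixed subspace. So $\Phi|_E$ is a holomorphic $Q$-equivariant map to an affine $Q$-variety of jets. Let $Z_0$ be the Zariski closure of its image.

The $h_i$ come from $Q$-invariant rational functions $r_i$ on $Z_0$. The ideal of their common denominators is nonzero and $Q$-stable. It therefore contains a nonzero finite dimensional $Q$-module $A$. The inclusion $A\longrightarrow\C[Z_0]$ and its products with the $r_i$ define the required sections of $\cE=E\times_QA^*$. For general $t\in\C$, the section $s_1-ts_0$ vanishes on the divisor $\{h_1=t\}$.

If $V$ has rank one, then $Q$ is a Borel subgroup, and we may take $A$ of dimension one. Then $\cE=L^kM^m$, and the sections extend by Hartogs' theorem. As $\deg\cE>0$, we have $k>0$.
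\end{proof}

\begin{proposition}\label{prop: rank zero}
The rank of $V$ is not zero.
\end{proposition}

\begin{proof}
Otherwise $Q={\rm SO}(4,\C)$, and $\cE$ is a direct summand of a sum of tensor powers of $TX$. So $\cE$ is semistable of degree zero. No nonzero section of it can vanish on a divisor, contrary to Lemma \ref{lem: ratio}.
\end{proof}

\section{Null foliations and local homogeneity}\label{sec: four}

\subsection{A parallel null plane}

In this subsection $V=N$ has rank two.

\begin{lemma}\label{lem: tangent}
We have $N\subset\cF$, or equivalently $\cC\subset N$.
\end{lemma}

\begin{proof}
Since $N$ is parallel, $\nabla$ induces a connection on $\cE$. For $v,v'\in N$, the curvature satisfies
$$g(R(v,v')a,b)\,=\,g(R(a,b)v,v')\,=\,0\,.$$
So $\nabla$ is flat along the leaves of $N$, and the $j$-th derivative of $s_i$ along $N$ is a homomorphism ${\rm S}^jN\longrightarrow\cE$.

The minimal slope of ${\rm S}^jN$ tends to infinity with $j$. Indeed, $N$ is either semistable of positive slope, or an extension of two rank one sheaves of positive degree. The derivatives therefore vanish for large $j$. It follows that $h_i\circ\exp$, which is defined near the zero section of $N$, is a ratio of sections that are polynomial on the fibers of $N$. It extends to a meromorphic function $\widehat h_i$ on the projective completion of $N$.

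Let $u_1,u_2$ be independent local functions constant along the leaves. By Lemma \ref{lem: plane}, the vector fields $du_1,du_2$ are parallel along $N$ and have zero divergence. Choose coordinates $(u_1,u_2,y_1,y_2)$ in which they are $\partial/\partial y_1,\partial/\partial y_2$. Then
$$\Omega\,=\,a(u)\,du_1\wedge du_2\wedge dy_1\wedge dy_2\,,\qquad\exp(u,y;v)\,=\,(u,y+v)\,.$$
Thus $\exp^*\Omega$ extends to a closed holomorphic form $\widehat\Omega$ on the whole total space of $N$. It restricts to $\Omega$ on the zero section, so it is cohomologous to the pullback of $\Omega$. Moreover $d\widehat h_i\wedge\widehat\Omega=0$, since $dh_i\wedge\Omega=0$.

Suppose that $h_i$ is not constant along the leaves. Then a general level set of $\widehat h_i$ has a component $Y$ that dominates $X$. The form $\widehat\Omega$ restricts to zero on a Zariski open subset of $Y$. So the pullback of $\Omega$ is exact there, which contradicts Lemma \ref{lem: exact}.
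\end{proof}

\begin{proposition}\label{prop: rank two}
The rank of $V$ is not two.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: tangent}, $d\le2$. If $d=2$, then $N=\cC$. For coordinates $u_1,u_2$ on $B$, the tensors $\nabla du_i$ are invariant sections of ${\rm S}^2\cC$. They define a holomorphic connection on $T^*B$. Proposition \ref{prop: base}(1) then gives $\deg N=0$, which is false.

So $d=1$. In this proof, write $L=\cC=\pi^*K_B$ and $M=N/L$. As $M$ is a quotient of $N$, we have $\deg M>0$. The invariant flag $L\subset N\subset L^\perp\subset TX$ has successive quotients $L,M,M^{-1},L^{-1}$. Let $u$ denote a local coordinate on $B$. We will show in three steps that $\deg M=0$.

{\it Step 1. Some $L^kM^m$ with $m\ne0$ has a nonzero invariant section.}
Suppose not. The image of $\nabla du\in{\rm S}^2N$ in $M^2$ defines a global invariant section of $L^{-1}M^2$, so it is zero. The next component, in $LM$, then defines a global invariant section of $M$, so it is zero too. Thus $\nabla du=a(u)\,du\otimes du$. This is a connection on $K_B$, so $\deg L=0$.

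The tensor bundle containing $\tau$ has an invariant filtration with quotients of the form $L^kM^m$. The first nonzero component of $\tau$ is an invariant section of one of them, and it has a zero. By our supposition $m=0$. This contradicts $\deg L=0$.

The divisor of an invariant section is pulled back from $B$. So Step 1 shows that nonzero powers of $M$ and of $\det N=LM$ are pullbacks from $B$, compatibly with the action of $\cK$. In particular, $M$ and $\det N$ have invariant local frames. If one of them has a connection whose forms in these frames are basic, its degree is zero by Proposition \ref{prop: base}(1).

{\it Step 2. The bundle $N$ has invariant local frames.}
Let $\gamma$ be the connection form of $\nabla$ on $\det N$ in an invariant frame. It is invariant, and it is well defined up to basic forms. So $\gamma|_N$ is a global homomorphism $N\longrightarrow\cO_X$. This homomorphism vanishes, because quotients of $N$ have positive degree. Hence $\gamma$ is a local section of $N^\perp=N$.

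Since $\deg N>0$, the form $\gamma$ is not basic. So $du$ and $\gamma$ span $N$ at a general point. Therefore $\cI$ acts trivially on $N$ at a general point, and everywhere by continuity. The action of $\cK$ on $N$ is then a flat partial connection along $\cF$, and its parallel frames are invariant. We choose them in the form $(du,\omega)$.

{\it Step 3. We have $\nabla_v\omega=0$ for all $v\in N$.}
As $\nabla_vdu=0$ and $\gamma(v)=0$, the vector $\nabla_v\omega$ lies in $L$. The rule $v\otimes\omega\longmapsto\nabla_v\omega$ does not depend on the invariant frame. It defines a homomorphism $N\longrightarrow LM^{-1}$.

If $\cI=0$, then $\deg L=0$ by Proposition \ref{prop: base}(2). The target then has negative degree, and the homomorphism is zero.

If $\cI\ne0$, take $0\ne z\in\cI_x$. It is skew-symmetric and kills $N_x$, so its image is exactly $N_x$. It commutes with the endomorphism $\nabla\omega$, whose image lies in $N_x$. Hence $\nabla_{za}\omega=z\nabla_a\omega=0$ for all $a\in T_xX$.

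By Step 3, $\nabla\omega$ lies in $N\otimes N$. So $d\omega=\alpha\wedge\omega$ for a unique basic form $\alpha$. Replacing $\omega$ by $f_1(u)\omega+f_2(u)du$ replaces $\alpha$ by $\alpha+d\log f_1$. The forms $\alpha$ thus define a connection on $M$, and $\deg M=0$. This is the desired contradiction.
\end{proof}

\subsection{A null line}

Propositions \ref{prop: rank zero} and \ref{prop: rank two} apply to every Gauduchon metric. So $V=L$ has rank one, and we return to the notation of Lemma \ref{lem: line}.

\begin{lemma}\label{lem: flat}
The line bundle $M$ has a flat Hermitian metric.
\end{lemma}

\begin{proof}
For a Gauduchon metric close to the given one, we still have $\deg L>|\deg M|$. If $\deg M\neq0$ for such a metric, one of the flags $L\subset N_\pm\subset L^\perp\subset TX$ is its Harder--Narasimhan filtration. The positive part then has rank two, contrary to Proposition \ref{prop: rank two}.

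The cubes of Gauduchon forms fill an open subset of the space of real $\partial\overline\partial$-closed $(3,3)$-forms. So the Bott--Chern class of $M$ pairs to zero with this whole space. It vanishes by the duality between Bott--Chern and Aeppli cohomology.
\end{proof}

\begin{lemma}\label{lem: parallel}
Every holomorphic section of every bundle $L^kM^m$ is parallel along $L$. Consequently $L\subset\cF$, or equivalently $\cC\subset L^\perp$.
\end{lemma}

\begin{proof}
Differentiation along $L$ gives maps
$$\nabla_L\,:\,H^0(X,L^kM^m)\longrightarrow H^0(X,L^{k-1}M^m)\,.$$
These spaces vanish for negative $k$. If the first statement fails, there is therefore a section $s$ with $\nabla_Ls\ne0$ and $\nabla_L^2s=0$. The quotient $\zeta=s/\nabla_Ls$ is a meromorphic section of $L$ with $\nabla_L\zeta=1$.

By \eqref{eq: W}, the local generator $du$ of $L$ is parallel along $L$ and has zero divergence. So the vector field $\zeta$ has divergence one. Then $\Omega=d(\iota_\zeta\Omega)$ on a Zariski open subset, which contradicts Lemma \ref{lem: exact}. The second statement follows from Lemma \ref{lem: ratio}.
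\end{proof}

\begin{proposition}\label{prop: curve}
We have $d=1$ and $L=\cC=\pi^*K_B$.
\end{proposition}

\begin{proof}
Over $X_1$, the differential of $\pi$ induces a map $S\longrightarrow\pi^*TB$. We first show that
\begin{equation}\label{eq: no iso}
\text{\it none of $S$, $M$, $M^{-1}$ maps isomorphically onto $\pi^*TB$.}
\end{equation}
By Lemma \ref{lem: ratio}, some invariant section $s$ of $L^kM^m$ has a nonzero divisor, necessarily of the form $\pi^*D$. By Lemmas \ref{lem: line} and \ref{lem: parallel}, $\nabla s/s$ is an invariant meromorphic section of $S^*$. If \eqref{eq: no iso} fails, its restriction to the bundle in question defines a meromorphic one-form on $B$. This form differs from $df/f$ by a holomorphic form, for any local equation $f$ of $D$. So $\cO_B(D)$ has a holomorphic connection. This contradicts Proposition \ref{prop: base}(1), and \eqref{eq: no iso} follows.

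By Lemma \ref{lem: parallel}, $d\le3$. There are four cases to exclude.

{\it Case $d=3$.} Here $\cC=L^\perp$ and $\cF=L$. A skew-symmetric endomorphism that kills a hyperplane is zero, so $\cI=0$. Proposition \ref{prop: base}(2) gives $\deg L=0$, which is false.

{\it Case $d=2$ and $L\not\subset\cC$.} At a general point, $\cC$ maps isomorphically onto $S$, so it is a nondegenerate plane. A nonzero element of $\cI$ kills $\cC$, and is an infinitesimal rotation of $\cC^\perp$. It acts trivially on $M$ and by a nonzero scalar on $L$. It then cannot annihilate $s_0$, since $k>0$. Hence $\cI=0$, and $\deg\cC=0$.

The determinant of $\cC\longrightarrow S$ is now a nonzero section of a line bundle of degree zero. So this map is an isomorphism over $X_1$. Its dual contradicts \eqref{eq: no iso}.

{\it Case $d=2$ and $L\subset\cC$.} We use the computation behind Bogomolov's bound for line subsheaves of the cotangent bundle, in the form given by Demailly \cite{De}. Since $L$ is invariant, over a chart of $B$ it is generated by a basic form $\theta$. Write $s_j=\theta^k\otimes t_j$, and use the metric of Lemma \ref{lem: flat} to put
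$$\psi\,=\,\frac1k\log\big(|t_0|^2+|t_1|^2+|t_2|^2\big)\,.$$
This function is plurisubharmonic, hence constant on the fibers of $\pi$. The local forms $\beta=e^\psi\,i\theta\wedge\overline\theta$ glue to a continuous form on the orbifold surface $B$.

For smooth $\psi$, setting $\chi=d\theta+\partial\psi\wedge\theta$, one has
$$i\partial\overline\partial\beta\,=\,e^\psi\big(i\partial\overline\partial\psi\wedge i\theta\wedge\overline\theta+\chi\wedge\overline\chi\big)\,.$$
By local regularization of $\psi$, the current $i\partial\overline\partial\beta$ is a nonnegative measure on $B$. As $h_1$ and $h_2$ are independent, $\psi$ is strictly plurisubharmonic at a general point. So this measure has positive mass, which contradicts Stokes' theorem.

{\it Case $d=1$ and $\cC\ne L$.} The map $S\longrightarrow\pi^*TB$ is nonzero on one of the summands $M^{\pm1}$. This summand has degree zero, while $\deg\pi^*TB\le0$ by Proposition \ref{prop: base}(3). So it maps isomorphically, contrary to \eqref{eq: no iso}.
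\end{proof}

\subsection{Fibrations by null hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm: four}]
It remains to exclude the situation of Proposition \ref{prop: curve}. There $\deg\pi^*K_B=\deg L>0$. By Proposition \ref{prop: base}, $K_B$ has no holomorphic connection, and $\cI\ne0$.

Let $u$ be a coordinate on $B$. The field $W$ of \eqref{eq: W} is defined over the whole chart. It is invariant and tangent to the fibers. For another coordinate $\widetilde u=f(u)$,
\begin{equation}\label{eq: change}
\widetilde W\,=\,W+\varphi\,du\,,\qquad\varphi\,=\,\frac{f''}{2f'}\,.
\end{equation}
So the class of $W$ is a global section $w$ of $S=M\oplus M^{-1}$. If $w=0$, the basic forms $2W$ define a connection on $K_B$. Hence $w\neq0$, and $w$ vanishes nowhere because $\deg M=0$. The function $g(W,W)=g(w,w)$ is constant. By \eqref{eq: W}, for every tangent vector $a$,
\begin{equation}\label{eq: two}
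g(\nabla_aW,W)\,=\,0\,,\qquad du(\nabla_aW)\,=\,-g(W,W)\,du(a)\,.
\end{equation}

At any point $x$, take $0\ne z\in\cI_x$. It kills $du$ and $W$, so its image is the plane orthogonal to both. It also commutes with the endomorphism $\nabla W$.

{\it Suppose that $g(W,W)\ne0$.} Then $W^\perp$ is a nondegenerate space of dimension three. On it $z$ is a nonzero skew-symmetric map that kills a null vector, so $z$ is a regular nilpotent. By \eqref{eq: two}, $\nabla W$ takes values in $W^\perp$. Its restriction to $W^\perp$ commutes with $z$, so it has only one eigenvalue. By \eqref{eq: two} again, this eigenvalue is $-g(W,W)$.

Thus $W$ has divergence $-3g(W,W)\ne0$. On a general fiber $F$ this gives $d(\iota_W\eta)=-3g(W,W)\,\eta$, which contradicts Lemma \ref{lem: exact}.

{\it Suppose that $g(W,W)=0$.} The plane $N$ spanned by $du$ and $W$ is totally null. It is both the kernel and the image of $z$. By \eqref{eq: two}, $\nabla W$ takes values in $N$. As it commutes with $z$, it also vanishes on $N$. Hence
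$$\nabla W\,=\,b\,W\otimes W+a_1\,W\otimes du+a_2\,du\otimes W+a_3\,du\otimes du\,,$$
where the coefficients are functions of $u$. Under the change \eqref{eq: change}, one finds
$$\widetilde b\,=\,b\,,\qquad\widetilde a_1\,d\widetilde u\,=\,\big(a_1+(1-b)\varphi\big)\,du\,.$$
So $b$ is a constant. If $b\ne1$, the forms $2a_1du/(1-b)$ define a connection on $K_B$. Therefore $b=1$.

We have $dW=(a_1-a_2)W\wedge du$. Near a point of a general fiber $F$ we may thus write $W|_F=dy$, with $y$ nonconstant. Let $\fk$ be the Killing algebra near this point. For $\xi\in\fk$, the invariance of $W$ gives
$$d\big(W(\xi)\big)\,=\,(a_2-a_1)\,W(\xi)\,du\,.$$
So $W(\xi)$ is locally constant on $F$, and it vanishes identically if it vanishes at one point. The fields with $W(\xi)=0$ therefore form a hyperplane $\fk_0\subset\fk$. They are orthogonal to $du$ and $W$, so they can be written $\xi=f_1\,du+f_2\,W$.

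For such a field, the symmetric part of
$$\nabla\xi\,=\,df_1\otimes du+df_2\otimes W+f_1\nabla du+f_2\nabla W$$
vanishes. Evaluating it with one argument in $N$ shows that $df_1$ and $df_2$ lie in $N$. The coefficient of $W\otimes W$ then gives $df_2=-f_2W+f_3\,du$ for some function $f_3$. The identity $d(df_2)=0$ and the mixed coefficient give two more equations. On $F$, the three equations read
\begin{align*}
df_2\,&=\,-f_2\,dy\,,\\
df_3\,&=\,\big(-f_3+(a_1-a_2)f_2\big)\,dy\,,\\
df_1\,&=\,\big(-2f_1-f_3-(a_1+a_2)f_2\big)\,dy\,.
\end{align*}
This is a triangular system with constant coefficients and eigenvalues $-1,-1,-2$. So $f_1|_F$ and $f_2|_F$ are exponential polynomials in $y$ with negative exponents.

Since $N$ is totally null, the form $du\wedge W$ is self-dual or anti-self-dual. Let $\xi=f_1du+f_2W$ and $\widehat\xi=\widehat f_1du+\widehat f_2W$ be in $\fk_0$, and let $\xi'\in\fk$. Then on $F$
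$$\eta(\xi,\widehat\xi,\xi')\,=\,{\rm const}\cdot\big(f_1\widehat f_2-f_2\widehat f_1\big)\,W(\xi')\,.$$
Such triples span $\Lambda^3\fk$. So the cocycle $\eta_x$, and with it the class $c(x)$ of \eqref{eq: class}, is an exponential polynomial in $y$ with negative exponents. But $c$ is locally constant and nonzero on $F$, by Proposition \ref{prop: class}. This is a contradiction.

Hence \eqref{eq: assumption} is impossible, which is the first assertion of the theorem. By \cite[Lemma 3.2]{D1}, on a compact complex manifold where nonzero holomorphic tensors vanish nowhere, all holomorphic geometric structures of affine type are locally homogeneous. This gives the second assertion.
\end{proof}

\end{document}
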